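\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Holant}{\mathrm{Holant}}

\begin{document}

\title{Approximate Counting via Correlation Decay on General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every spin system with strong spatial mixing on the graphs of maximum degree $\Delta$ has an FPTAS on these graphs. The same holds for every Holant problem with finitely many nonnegative constraint functions. The number of states, the hard constraints and the exponential rate of decay are arbitrary. This implication was known for two-state spin systems, for apex-minor-free graphs, and when the decay is faster than the growth of the graph.

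We obtain it by showing that strong spatial mixing on these graphs is equivalent to coupling independence. The proof applies the mixing hypothesis to larger instances spliced together from smaller ones, and works for every class closed under cutting and splicing, such as triangle-free graphs or bipartite graphs. Some condition on the class is necessary: we construct a family of bounded-degree graphs on which a fixed Holant problem has strong spatial mixing but has no FPRAS unless $\mathrm{NP}=\mathrm{RP}$.
\end{abstract}

\section{Introduction}

A \emph{spin system} with $q$ states is given by a symmetric function $\Phi:[q]^2\to\mathbb{R}_{\ge0}$ and a field $\lambda:[q]\to\mathbb{R}_{>0}$. Its \emph{partition function} on a graph $G(V,E)$ is
\[
Z(G)=\sum_{\sigma\in[q]^V}\prod_{uv\in E}\Phi(\sigma(u),\sigma(v))\prod_{v\in V}\lambda(\sigma(v)).
\]
In a \emph{Holant problem} the variables are the edges. An instance $\Omega$ of $\Holant(\cG,\cF)$ consists of a graph from the family $\cG$ and a function $f_v\in\cF$ of arity $\deg(v)$ at each vertex $v$. Its partition function is
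\[
\mathrm{hol}(\Omega)=\sum_{\sigma\in[q]^E}\prod_{v\in V}f_v\left(\sigma|_{E(v)}\right).
\]
For nonnegative weights, the summands define a Gibbs measure. \emph{Strong spatial mixing} (SSM) says that, under any conditioning, the variables at distance $r$ from a given variable have a joint influence on it that is exponentially small in $r$.

We study whether SSM alone implies a deterministic fully polynomial-time approximation scheme (FPTAS) for the partition function. Under SSM, a ball of radius $O(\log n)$ determines a marginal to the required precision. The difficulty is that this ball may contain the whole graph. Three ways around the difficulty are known.

\paragraph{Restricting the model.}
For two-state spin systems, Weitz~\cite{Wei06} replaces the graph by its tree of self-avoiding walks. Thus SSM on the graphs of maximum degree $\Delta$ gives an FPTAS on these graphs. For more states, the analogous recursions~\cite{GK07,NT07} need stronger hypotheses than SSM, and trees need not be the extremal case~\cite{Sly08}.

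\paragraph{Restricting the graph.}
Yin and Zhang~\cite{YZ13} solve the ball exactly when it has small treewidth. They show that SSM implies an FPTAS on apex-minor-free graphs, including planar graphs, for Holant problems with regular symmetric functions. They also assume \emph{tractable search}, meaning that partial configurations can be extended to feasible ones efficiently whenever this is possible. On graphs of subexponential growth, SSM is known to give efficient samplers~\cite{DSVW04,FGY22,AJ22}.

\paragraph{Strengthening the hypothesis.}
\emph{Coupling independence}~\cite{CZ23} says that the effect of conditioning on one variable can be realized by a coupling with $O(1)$ expected disagreements. Chen, Feng, Guo, Zhang and Zou~\cite{CFGZZ24} prove that it gives an FPTAS for permissive spin systems of bounded degree. Coupling independence bounds the \emph{sum} of the influences on all variables. Deriving it from SSM by a union bound requires the decay to beat the growth of spheres.

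\subsection{Our results}

On the family of all graphs of maximum degree $\Delta$, we show that none of these restrictions is needed.
\begin{itemize}
\item For every spin system, and every Holant problem with finitely many nonnegative functions, SSM at any exponential rate implies an FPTAS. Moreover, SSM is equivalent to coupling independence. The same holds on bipartite graphs and under any lower bound on the girth. We assume neither symmetry of the Holant functions, nor permissiveness, nor tractable search.
\item For every spin system, SSM on trees of maximum degree $\Delta$ implies an FPTAS on graphs of maximum degree $\Delta$ and sufficiently large constant girth.
\item The implication from SSM to FPTAS does not hold for all families of bounded-degree graphs, unless $\mathrm{NP}=\mathrm{RP}$.
\end{itemize}

We use the standard form of SSM, with a constant prefactor, and we assume bounded degree. The theorem of~\cite{YZ13} also allows unbounded degree and a prefactor $\mathrm{poly}(n)$, and we do not recover these two features. Our route through coupling independence cannot allow such a prefactor for general classes: the low-temperature Ising model on forests satisfies SSM with prefactor $n$, but it is not coupling independent. The exponent of our running time depends only on the problem, but we give no explicit bound on it.

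\paragraph{Technical contributions.}
We apply SSM to instances other than the input. Attach very deep gadgets, called \emph{probes}, at many variables at distance $R$ from a variable $v$. Changing the far boundary of a probe perturbs its attachment point so slightly that the effects on $v$ add up almost linearly. SSM for the enlarged instance then bounds the sum of the influences of the attachment points by $O(e^{-\alpha R})$, however many there are. Here $\alpha$ is the rate in SSM.

Attaching probes changes the Gibbs measure. We handle this by realizing the attachment of a probe as one outcome of a noisy observation of the original configuration. We observe a sparse random subset of the sphere in this way. By symmetry, the bound for the probed variables passes to the rest of the sphere. The cost of the observations is a smaller instance of the same problem, which we bound recursively.

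\subsection{Related work}

Chen, Liu, Mani and Moitra~\cite{CLMM23} obtain rapid mixing on graphs of large girth from two hypotheses on trees, SSM and decay of total influence. Our results show that the first implies the second. We borrow from their work the ideas of revealing a sphere in random order and of bounding the total influence in terms of itself. The decay of influence under coupling independence (Lemma~\ref{lem:decay}) is due to~\cite{CFGZZ24}. For permissive spin systems their algorithm could replace ours; we give a short recursion which also covers general hard constraints.

Under suitable positivity assumptions, coupling independence also yields optimal mixing of Glauber dynamics~\cite{CZ23,CLV21} and exact local sampling~\cite{LWYZ26}. For the antiferromagnetic Potts model it yields zero-freeness~\cite{SS26}. Deterministic counting beyond bounded degree is studied, for particular models and parameter ranges, in~\cite{LY26,YZ26}.

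\section{Models and statement of results}

\subsection{Correlation decay}

A configuration is \emph{feasible} if it has positive weight, and a partial configuration is feasible if it has a feasible extension. Two variables are adjacent if they occur in a common constraint, and $\dist$ is the resulting distance. We write $\mu_v^\sigma$ for the marginal of the Gibbs measure $\mu$ at $v$ conditioned on $\sigma$.

\begin{definition}[Strong spatial mixing]\label{def:ssm}
A spin system or Holant problem has SSM on a graph family if there are $C_0,\alpha>0$ such that, for every instance, every variable $v$ and all feasible $\sigma,\tau\in[q]^\Lambda$,
\[
\|\mu_v^\sigma-\mu_v^\tau\|_{\TV}\le C_0e^{-\alpha\,\dist(v,A)},
\]
where $A\subseteq\Lambda$ is the set on which $\sigma$ and $\tau$ differ.
\end{definition}

Let $W_1(\nu,\nu')$ be the least expected Hamming distance in a coupling of $\nu$ and $\nu'$.

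\begin{definition}[Coupling independence]
A family of Gibbs measures is coupling independent if there is a constant $K$ such that $W_1(\nu^{v=a},\nu)\le K$ whenever $\nu$ is a member of the family conditioned on a feasible partial configuration and $\nu_v(a)>0$.
\end{definition}

The usual definition compares two values of $v$, and is equivalent to this one up to a factor of two.

\subsection{Networks and stable classes}

We treat both kinds of problems together. Fix $q,d\ge2$, $B\ge1$ and $\lambda:[q]\to[1/B,B]$. A \emph{network} consists of variables with domain $[q]$ and of constraints. A constraint is a function of at most $d$ arguments, called its \emph{slots}, with values in $\{0\}\cup[1/B,B]$. Each slot is either attached to a variable or fixed to a value. Each variable has an ordered list of between $1$ and $d$ slots.

The weight of a configuration $x$ is $\prod_v\lambda(x_v)$ times the product of the constraints. A network is \emph{feasible} if some configuration is. A ball of radius $r$ contains at most $d^{2r}$ variables. In algorithmic statements, all weights come from a fixed finite set of algebraic numbers.

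\begin{definition}[Stable class]
A class $\cN$ of networks is \emph{stable} if it is closed under the following operations.
\begin{enumerate}
\item (Cutting) Delete a variable and fix its slots to arbitrary, possibly different, values.
\item (Splicing) Take disjoint copies of $N,N'\in\cN$, and variables $u$ of $N$ and $u'$ of $N'$ with the same number of slots. Delete $u$ and $u'$. For each $i$, attach the $i$-th slot of $u$ and the $i$-th slot of $u'$ to a new variable.
\end{enumerate}
The class has SSM if there are $C_0,\alpha>0$ with the following property. For any $N\in\cN$, any set $A$ of variables and any $v\notin A$, the marginals at $v$ in two feasible cuttings of $A$ differ by at most $C_0e^{-\alpha\,\dist(v,A)}$ in total variation.
\end{definition}

Conditioning on a variable, which we call \emph{pinning}, is a special case of cutting. Cutting never decreases distances. Hence variables that are cut in the same way in both networks may be left out of $A$.

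For $\Delta\ge2$ and $3\le g<\infty$, let $\cG_{\Delta,g}$ be the family of graphs of maximum degree at most $\Delta$ and girth at least $g$. We call $\cG_{\Delta,g}$ and the family of its bipartite members \emph{standard} families. In particular, the family $\cG_{\Delta,3}$ of all simple graphs of maximum degree at most $\Delta$ is standard.

\begin{proposition}\label{prop:standard}
If a spin system, or a Holant problem with finitely many nonnegative functions, has SSM on a standard family $\cG$, then its instances lie in a stable class with SSM. For spin systems this also holds for the forests of maximum degree at most $\Delta$.
\end{proposition}

\begin{proof}
For a spin system, take all graphs in $\cG$ with some leaves regarded as fixed slots. Isolated vertices contribute a known factor and are ignored. Cutting splits a vertex into pinned leaves. Splicing deletes $u$ and $u'$ and joins their neighbors in pairs by paths of length two. A new cycle contains a path of the first graph that joins two neighbors of $u$ and avoids $u$, so the girth does not decrease. Bipartiteness is preserved as well. Two cuttings of the same set are two pinnings of one graph, so the class has SSM.

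For a Holant problem, put $\lambda\equiv1$. Take all networks whose constraints are functions in $\cF$ of arity at most $\Delta$, and whose variables are the edges of a graph in $\cG$ on these constraints. The remaining slots are fixed. Cutting deletes an edge, and splicing replaces edges $ab,a'b'$ of two disjoint graphs by $aa',bb'$. Both preserve $\cG$.

To check SSM, consider a cut network with $k$ fixed slots. Take a $k$-regular bipartite graph of girth at least $g$ with a proper $k$-edge-coloring. Put a copy of the network at each of its vertices, and join the copies of the $i$-th fixed slot along the edges of color $i$. A cycle in the result either lies in one copy or projects to a closed trail, so we obtain a Holant instance on a graph in $\cG$. Pinning the new edges to the values of their slots gives independent copies of the cut network. Projecting onto one copy shows that the edges coming from $A$ are at distance at least $\dist(v,A)$ from each copy of $v$. Now apply Definition~\ref{def:ssm}.
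\end{proof}

\subsection{Main results}

\begin{theorem}\label{thm:stable}
Every stable class with SSM is coupling independent, and its partition function has an FPTAS.
\end{theorem}

\begin{theorem}\label{thm:main}
Let $\cG$ be a standard family. For every spin system, and every Holant problem with finitely many nonnegative functions, SSM on $\cG$ implies an FPTAS on $\cG$. Moreover, SSM on $\cG$ is equivalent to coupling independence on $\cG$.
\end{theorem}

\begin{corollary}\label{cor:tree}
If a spin system has SSM on the trees of maximum degree at most $\Delta$, then it has an FPTAS on $\cG_{\Delta,g}$ for some constant $g$.
\end{corollary}

\begin{theorem}\label{thm:hard}
There are a set $\cF$ of four nonnegative symmetric functions on the Boolean domain and a family $\cG$ of graphs of maximum degree $9$ such that $\Holant(\cG,\cF)$ has SSM and tractable search, but has no FPRAS unless $\mathrm{NP}=\mathrm{RP}$.
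\end{theorem}

We do not know whether closure under cutting alone suffices in Theorem~\ref{thm:stable}.

\section{Structure of spatially mixing networks}

From now on $\cN$ is a stable class with SSM, unless stated otherwise. The letter $C$ and the $O(\cdot)$ notation denote constants that depend only on $\cN$. They may change from line to line.

\emph{Opening} a variable means replacing it by one separate variable for each of its slots, each with field $\sqrt\lambda$. We call the variables of an opened network its \emph{sites}. An opened network need not belong to $\cN$.

We first show that hard constraints have bounded range. The property is a relative of topological strong spatial mixing~\cite{Bri18}.

\begin{lemma}\label{lem:glue}
There is a constant $r_0$ with the following property. Open any set $O$ of variables of $N\in\cN$, and let $A,A'$ be sets of sites at distance at least $r_0$. If $a\in[q]^A$ and $a'\in[q]^{A'}$ are each feasible, then $(a,a')$ is feasible.
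\end{lemma}

\begin{proof}
Fix an integer $r\ge1$ with $C_0e^{-\alpha r}<1$, and put $r_0=2r$. Choose feasible configurations $\sigma$ extending $a$ and $\tau$ extending $a'$ whose set $D$ of disagreements is as small as possible.

Suppose that no connected component of $D$ meets both $A$ and $A'$. Use $\sigma$ on the components that meet $A$, and $\tau$ everywhere else. Each constraint then sees either $\sigma$ or $\tau$, so this is a feasible extension of $(a,a')$.

Otherwise some $w\in D$ is at distance at least $r$ from $A\cup A'$, and we derive a contradiction. First let $O=\emptyset$. Pin $A\cup A'$ and the complement of $D$, once according to $\sigma$ and once according to $\tau$. By SSM the supports of the two marginals at $w$ intersect. This gives feasible extensions of $a$ and $a'$ that agree outside $D\setminus\{w\}$, contradicting minimality.

For general $O$, start with a root copy of $N$. At each $u\in O$, splice a fresh copy of $N$ through its own $u$. Repeat at the unspliced $O$-variables of the fresh copies, for $r$ rounds in all. The result is in $\cN$, and any $O$-variables still unspliced are at distance at least $r$ from the root copy. Once these are opened, the sites project onto the sites of the opened $N$, preserving adjacency, and $\sigma,\tau$ lift to feasible configurations.

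Fix the slots of the unspliced $O$-variables, all lifts of $A\cup A'$, and all lifts of sites outside $D$, once according to $\sigma$ and once according to $\tau$. These are two feasible cuttings that differ only at distance at least $r$ from the root copy of $w$. As before, they have feasible configurations that agree there. Restricting them to the root copy gives the same contradiction.
\end{proof}

\begin{corollary}\label{cor:search}
In polynomial time one can find a feasible configuration of a given $N\in\cN$, or determine that there is none.
\end{corollary}

\begin{proof}
Open all variables and choose a nonzero entry of each constraint. Then close the variables one at a time. To close $u$, search exhaustively for a feasible configuration that is constant on the slots of $u$ and agrees with the current one at distance at least $r_0$ from them. If $N$ is feasible, Lemma~\ref{lem:glue} shows that every search succeeds.
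\end{proof}

The \emph{signature} of $N$ at distinct variables $u_1,\dots,u_p$ is the array $T(y_1,\dots,y_p)$ whose entry is the total weight of $N$ with these variables opened and the slots of $u_i$ set to $y_i$. Splicing at $u_i$ with a network of signature $m$ contracts the index $y_i$ with $m$. This is the reason for the field $\sqrt\lambda$. A \emph{normalized} signature is scaled so that the squares of its entries sum to $1$.

\begin{lemma}\label{lem:lower}
There is a constant $b>0$ such that, for every $N\in\cN$, all nonzero single-variable marginals, and all nonzero entries of normalized signatures at one or two variables, are at least $b$.
\end{lemma}

\begin{proof}
Let $A$ be a set of at most $2d$ sites, and let $A'$ consist of all sites at distance at least $r_0$ from $A$. By Lemma~\ref{lem:glue}, all feasible assignments to $A$ are compatible with the same assignments to $A'$. Once $A'$ is assigned, only $O(1)$ sites and factors remain undetermined. Hence the total weights of any two feasible assignments to $A$ are within a constant factor of each other.
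\end{proof}

\begin{definition}[Signals and links]
Let $N\in\cN$, and let $A$ be a set of variables at distance at least $D\ge1$ from a variable $o$. If two cuttings of $A$ have nonzero signatures at $o$, then the pair $(m,m')$ of normalized signatures is a \emph{signal of depth $D$}.

If the signature of $N$ at two distinct variables $v,u$ is nonzero, then its normalization is the \emph{link} from $u$ to $v$. We view it as a matrix with rows indexed by the assignments to the slots of $v$.
\end{definition}

\begin{lemma}\label{lem:signal}
Every signal of depth $D\ge r_0$ satisfies $|m'(y)-m(y)|\le Ce^{-\alpha D}m(y)$ for all $y$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:glue}, $m$ and $m'$ have the same support. Splice $N$ at $o$ with a copy of its first cutting. Under the two cuttings of $A$, the new variables have the laws $m(y)^2$ and $m(y)m'(y)/\langle m,m'\rangle$. Coupling these variables one at a time and using SSM shows that the laws are within $dC_0e^{-\alpha D}$ in total variation. By Lemma~\ref{lem:lower},
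\[
m'(y)/\langle m,m'\rangle=(1+O(e^{-\alpha D}))\,m(y).
\]
Taking norms gives $1/\langle m,m'\rangle=1+O(e^{-\alpha D})$. Since $\langle m,m'\rangle\le1$, the claim follows.
\end{proof}

\section{The Probes}

In this section we turn SSM into a bound on a sum of influences. With more than two states a perturbation has a direction, and different directions may decay at different rates. We therefore measure perturbations in a norm built from the signals themselves, in the spirit of the extremal norms of Rota and Strang~\cite{RS60}.

Regard all signatures at one variable as vectors in $\mathbb V=\bigoplus_{k=1}^d\mathbb R^{[q]^k}$, and all links as operators on $\mathbb V$. We write $|\cdot|$ for Euclidean norms and $\|\cdot\|$ for the corresponding operator norm. For an operator $M$, define $\widehat M$ on the exterior square $\wedge^2\mathbb V$ by $\widehat M(x\wedge y)=Mx\wedge My$. Its entries are the $2\times2$ minors of $M$.

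Let $M$ be a link and $(m,m')$ a signal of depth $D$. Splicing their networks and using $\|M\|\le1$ shows that $\widehat M(m\wedge m')$ is either zero or satisfies
\begin{equation}\label{eq:push}
\widehat M(m\wedge m')=c\,\tilde m\wedge\tilde m',\qquad 0<c\le1,\quad(\tilde m,\tilde m')\text{ a signal of depth }D+1.
\end{equation}

Let $\cA$ be the linear span of the operators $\widehat M$ over all links $M$. Let $U$ be the sum of their ranges, and $\Pi$ the orthogonal projection onto $U$. The transpose of a link is a link. So $\cA$ is closed under transposition, and $H=\Pi H\Pi$ for all $H\in\cA$. For an integer $D_0\ge r_0$, put
\[
\cS=\left\{e^{\alpha D}\,\Pi(m\wedge m') : D\ge D_0,\ (m,m')\text{ is a signal of depth }D\right\}.
\]

\begin{lemma}\label{lem:norm}
The closed convex hull of $\cS\cup(-\cS)$ is the unit ball of a norm $|\cdot|_*$ on $U$. Let $\|\cdot\|_*$ be its operator norm. There are constants $\gamma$ and $C$, independent of $D_0$, such that
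\begin{enumerate}
\item $|\xi|_*\le e^{\gamma D_0}|\xi|$ for all $\xi\in U$;
\item $\|H\|\le C\|H\|_*$ for all $H\in\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
The hull is bounded by Lemma~\ref{lem:signal}. Fix, independently of $D_0$, a basis of $\cA$ of the form $H_l=\widehat{M_l}$ with each $M_l$ a link. Any two nonzero columns of $M_l$, once normalized, form a signal of depth $1$. By~\eqref{eq:push}, every column of $(H_lH_l^{\mathsf T})^{D_0}H_l$ therefore lies in the hull. This matrix has the same range as $H_l$, and its nonzero singular values are at least $e^{-O(D_0)}$. These ranges span $U$, so the hull contains a Euclidean ball of $U$ of radius $e^{-\gamma D_0}$. Thus it defines a norm, and the first part holds.

By~\eqref{eq:push} we have $\|H_l\|_*\le1$. Expanding in the fixed basis gives $\|H\|_*\le C\|H\|$ for all $H\in\cA$. Now $\|H\|^2$ is the spectral radius of $H^{\mathsf T}H$ on $U$, and the spectral radius is at most any operator norm. Hence
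\[
\|H\|^2\le\|H^{\mathsf T}\|_*\|H\|_*\le C\|H\|\,\|H\|_*.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:probe}
Let $t=\dim U$. For all $k,R\ge1$ there are networks $Q_1,\dots,Q_t\in\cN$, called \emph{probes}, and seminorms $\rho_1,\dots,\rho_t$ on $\cA$ with the following properties. Each $Q_j$ has a root variable with normalized signature $m_j$, and the constant $C$ does not depend on $k$ or $R$.
\begin{enumerate}
\item Every link $M$ satisfies $\|\widehat M\|\le C\sum_j\rho_j(\widehat M)$. If $Mm_j=0$, then $\rho_j(\widehat M)=0$.
\item Let $N\in\cN$, and let $u_1,\dots,u_p$, $p\le k$, be distinct variables at distance at least $R$ from $v$. Suppose that splicing a copy of $Q_j$, through its root, at every $u_i$ gives a feasible network. Let $M_i$ be the link from $u_i$ to $v$ when all the copies except the one at $u_i$ are spliced. Then
\[
\sum_{i=1}^p\rho_j(\widehat{M_i})\le Ce^{-\alpha R}.
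\]
\end{enumerate}
\end{theorem}

\begin{proof}
There is nothing to prove if $t=0$. Let $\epsilon_D$ be the relative error in Lemma~\ref{lem:signal}. Choose $D_0\ge\max(R,r_0)$ so that $k\epsilon_D\le e^{-\alpha D/2}\le1/2$ for all $D\ge D_0$.

Choose $\eta_1,\dots,\eta_t\in\cS$ whose determinant in $U$ has absolute value at least half the supremum; this is a barycentric spanner~\cite{AK08}. By Cramer's rule, the coordinate functionals $\chi_l$ of this basis satisfy
\begin{equation}\label{eq:spanner}
\tfrac12\max_l|\chi_l(\xi)|\le|\xi|_*\le\sum_l|\chi_l(\xi)|.
\end{equation}
Write $\eta_j=e^{\alpha D_j}\Pi(m_j\wedge m_j')$. Let $Q_j$ be the cutting with signature $m_j$, and set $\rho_j(H)=|H\eta_j|_*$. By~\eqref{eq:spanner}, $\|H\|_*\le2\sum_j\rho_j(H)$. Also $\widehat M\eta_j=e^{\alpha D_j}Mm_j\wedge Mm_j'$. Together with Lemma~\ref{lem:norm}, this proves the first part.

For the second part, drop the index $j$. View the signature of $N$ at $v,u_1,\dots,u_p$ as a $p$-linear map $T$ into $\mathbb V$, scaled so that $z=T(m,\dots,m)$ is a unit vector. For $I\subseteq\{1,\dots,p\}$, let $z_I(s)$ be the value of $T$ with argument $(1-s)m+sm'$ in the positions of $I$ and $m$ in the others. Define the vector-valued polynomial
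\[
F_I(s)=\Pi(z\wedge z_I(s)).
\]

\emph{The values of $F_I$.}
Since $T$ is nonnegative, $z_I(1)$ is nonzero and has length at most $(1+\epsilon_D)^k\le2$. The pair $(z,z_I(1)/|z_I(1)|)$ is a signal of depth $D+R$. Indeed, a path from $v$ to the cut set of a probe needs $R$ steps to reach a new variable, and $D$ steps after the last new variable it visits. Hence $|F_I(1)|_*\le2e^{-\alpha(D+R)}$. For $0\le s\le1$, multilinearity makes $F_I(s)$ a convex combination of the vectors $F_{I'}(1)$ with $I'\subseteq I$. So $|F_I(s)|_*\le2e^{-\alpha(D+R)}$ on $[0,1]$.

\emph{The derivative of $F_I$.}
The coefficient of $s^l$ in $z_I(s)$ is at most $(k\epsilon_D)^lz$ in absolute value, entry by entry. Let $J=\lceil4+2\gamma/\alpha\rceil$, which is a constant. By Lemma~\ref{lem:norm}, the terms of $F_I$ of degree above $J$ have total $*$-norm on $[0,1]$ at most
\[
e^{\gamma D_0}\sum_{l>J}e^{-\alpha Dl/2}\le e^{\gamma D-\alpha DJ/2}\le e^{-2\alpha D}\le e^{-\alpha(D+R)}.
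\]
Markov's inequality says that a real polynomial of degree at most $J$, bounded in absolute value by $1$ on $[0,1]$, has derivative at most $2J^2$ in absolute value there. Apply it to each linear functional of the truncation of $F_I$. This gives
\begin{equation}\label{eq:markov}
|F_I'(0)|_*\le6J^2e^{-\alpha(D+R)}.
\end{equation}

\emph{Summing the influences.}
Fixing all arguments of $T$ except the $i$-th to $m$ gives a matrix $c_iM_i$. We have $c_i\ge1$, because $c_iM_im=z$. Therefore
\[
e^{\alpha D}F_I'(0)=e^{\alpha D}\sum_{i\in I}\Pi\big(c_iM_im\wedge c_iM_i(m'-m)\big)=\sum_{i\in I}c_i^2\,\widehat{M_i}\eta.
\]
For each $l$, use~\eqref{eq:markov} with $I$ the set of indices where $\chi_l(\widehat{M_i}\eta)$ is positive, and again with the set where it is negative. By~\eqref{eq:spanner}, $\sum_i|\widehat{M_i}\eta|_*\le24tJ^2e^{-\alpha R}$.
\end{proof}

\section{Coupling Independence}

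In this section we prove the first assertion of Theorem~\ref{thm:stable}. Let $X$ be a sample from the Gibbs measure of a feasible $N\in\cN$. Define
\[
I(v,u)=\sum_{a,c\in[q]}\big|\Pr[X_v=a,X_u=c]-\Pr[X_v=a]\Pr[X_u=c]\big|.
\]

\begin{lemma}\label{lem:minor}
If $M$ is the link from $u$ to $v$, then $I(v,u)\le C\|\widehat M\|$.
\end{lemma}

\begin{proof}
The joint law $\pi$ of $(X_v,X_u)$ is obtained by restricting $M$ to constant tuples, rescaling rows and columns by powers of $\lambda$, and normalizing. By Lemma~\ref{lem:lower} all these factors are bounded. Finally,
\[
\pi(a,c)-\Pr[X_v=a]\Pr[X_u=c]=\sum_{a',c'}\big(\pi(a,c)\pi(a',c')-\pi(a,c')\pi(a',c)\big),
\]
and each summand is a bounded multiple of a minor of $M$.
\end{proof}

\subsection{Probes as observations}

Let $\In(u)$ be the set of variables at distance less than $r_0$ from $u$, and $\partial u$ the set at distance exactly $r_0$. For $x\in[q]^{\partial u}$, let $Z_u(x)$ be the partition function of $\In(u)$ and of the constraints meeting it, with boundary values $x$. Given probes as in Theorem~\ref{thm:probe}, let $Z_{u,j}(x)$ be the same sum with $u$ opened and contracted with $m_j$. If the numbers of slots do not match, set $Z_{u,j}=0$.

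\begin{lemma}\label{lem:support}
In a feasible $N\in\cN$, either $Z_{u,j}\equiv0$, or $Z_u(x)/C\le Z_{u,j}(x)\le CZ_u(x)$ for all $x$.
\end{lemma}

\begin{proof}
Open $u$ and $\partial u$. The network splits into the inner part defining $Z_u$ and a feasible outer part. By Lemma~\ref{lem:glue}, the pairs $(y,x)$ of positive inner weight, where $y$ assigns the slots of $u$, form a product set. Since $N$ is feasible, some constant tuple $y$ occurs in it. Hence $Z_{u,j}$ is either zero or has the same support as $Z_u$. Each is a sum of $O(1)$ products of $O(1)$ factors. The nonzero factors are bounded above and below, by Lemma~\ref{lem:lower} in the case of $m_j$.
\end{proof}

For a sufficiently small constant $\kappa>0$, define the \emph{observation} $Y_u$ as follows. Given $X$,
\[
Y_u=\begin{cases}
\text{the label }j&\text{with probability }\kappa\,Z_{u,j}(X_{\partial u})/Z_u(X_{\partial u}),\quad 1\le j\le t,\\
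\text{the tuple }X_{\partial u}&\text{otherwise.}
\end{cases}
\]
Different observations are independent given $X$. They play a role like that of the auxiliary variables of Edwards and Sokal~\cite{ES88}.

Call a set of variables \emph{separated} if its pairwise distances exceed $2r_0$. Suppose that $P$ is separated and that we condition on $Y_P=(Y_u)_{u\in P}$. Then the variables outside $\bigcup_{u\in P}\In(u)$ have the same law as in the following member of $\cN$:
\begin{equation}\label{eq:install}
\text{for each }u\in P,\text{ splice }Q_j\text{ at }u\text{ if }Y_u=j,\text{ and pin }\partial u\text{ to }Y_u\text{ otherwise.}
\end{equation}
Indeed, summing out $\In(u)$ leaves the factor $Z_u$. By Lemma~\ref{lem:support}, multiplying by the likelihood of the label $j$ replaces this factor with $\kappa Z_{u,j}$.

\subsection{The recursion}

Fix $n$. Let $K_n$ be the supremum of $|\E[g\mid X_v=a]-\E g|$ over all feasible $N\in\cN$, all $v$ and $a$ with $\mu_v(a)>0$, and all functions $g:[q]^W\to\mathbb R$ of a set $W$ of at most $n$ variables that are $1$-Lipschitz in Hamming distance. Clearly $K_n\le n$. By Kantorovich duality, it suffices to bound $K_n$ independently of $n$. Note that the size of $N$ is not restricted.

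For such a choice put $f=\mathbf 1[X_v=a]$. For a collection $\cH$ of random variables, put
\[
c(\cH)=\Cov\big(\E[f\mid\cH],\,\E[g\mid\cH]\big).
\]
Let $\Gamma(k,r)$ be the supremum of $|c(X_S)|$ over all these choices and all sets $S$ of at most $k$ variables at distance at least $r$ from $\{v\}\cup W$. It is nondecreasing in $k$ and nonincreasing in $r$. Since $|\E[g\mid X_u]-\E g|\le K_n$, we have
\begin{equation}\label{eq:single}
|c(X_u)|\le K_n\,I(v,u)\qquad\text{and, by SSM,}\qquad\Gamma(1,r)\le C_0e^{-\alpha r}K_n.
\end{equation}

By the law of total covariance, $c(\cH,X_S)-c(\cH)$ is the expectation of $c(X_S)$ computed conditionally on $\cH$. Suppose that the conditional law of $X_v,X_W,X_S$ always comes from a network in $\cN$ in which the unpinned part of $S$ is at distance at least $r$ from $\{v\}\cup W$. Then
\begin{equation}\label{eq:reveal}
|c(\cH,X_S)-c(\cH)|\le\Gamma(|S|,r).
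\end{equation}
In particular, $\Gamma(k+k',r)\le\Gamma(k,r)+\Gamma(k',r)$.

\begin{lemma}\label{lem:recursion}
For $1\le p\le k$ and $r>r_0$,
\[
\Gamma(k,r)\le C\,\Gamma(p,r-r_0)+C\,\frac kp\,e^{-\alpha r}K_n.
\]
\end{lemma}

\begin{proof}
Every set of variables is a union of $O(1)$ separated sets, and pinning one of them leaves the others separated. By the law of total covariance, it suffices to bound $|c(X_S)|$ for separated $S$. We may assume $p\le|S|\le k$.

Take the probes for the parameters $k$ and $R=r$, and generate $Y_u$ for all $u\in S$. Independently, choose a uniformly random order $u_1,u_2,\dots$ of $S$. Put
\[
P=\{u_1,\dots,u_{p-1}\},\qquad S'=S\setminus P,\qquad \partial P=\bigcup_{u\in P}\partial u.
\]

\emph{The cost of observing $P$.}
Fix the order. By~\eqref{eq:reveal}, $|c(X_S)-c(X_{S'})|\le\Gamma(p,r)$. Let $\cH$ be either empty or $X_{S'}$. Given $X_{\partial P}$, the observations $Y_P$ are independent of $X$, so
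\[
c(\cH,X_{\partial P})=c(\cH,Y_P,X_{\partial P}).
\]
By~\eqref{eq:install} and~\eqref{eq:reveal}, both $c(\cH)$ and $c(\cH,Y_P)$ are within $\Gamma(d^{2r_0}p,r-r_0)$ of this value. The distance condition holds in the modified network, because a path from $\{v\}\cup W$ meets $\partial P$ before it meets any new variable. Using $c(\emptyset)=0$ and subadditivity, we obtain
\begin{equation}\label{eq:cost}
|c(X_S)|\le C\,\Gamma(p,r-r_0)+|c(Y_P,X_{S'})-c(Y_P)|.
\end{equation}

\emph{The cost of revealing $S'$.}
For $i\ge p$, let $S_i=\{u_p,\dots,u_{i-1}\}$. Let $N_i$ be the network obtained by carrying out~\eqref{eq:install} on $P$ and pinning $S_i$ to $X_{S_i}$. Let $M^{(i)}$ be its link from $u_i$ to $v$. Reveal $S'$ one variable at a time. By~\eqref{eq:single}, Lemma~\ref{lem:minor} and Theorem~\ref{thm:probe}(1), the last term of~\eqref{eq:cost}, averaged over the order, is at most
\begin{equation}\label{eq:steps}
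CK_n\sum_{i=p}^{|S|}\sum_{j=1}^t\E\,\rho_j\big(\widehat{M^{(i)}}\big).
\end{equation}

Fix $i$ and $j$. The constraints meeting $\In(u_i)$ are the same in $N_i$ as in $N$. If $Z_{u_i,j}\equiv0$, then $M^{(i)}m_j=0$ and the seminorm vanishes. Otherwise, by Lemma~\ref{lem:support}, the event $Y_{u_i}=j$ has probability at least $\kappa/C$ given the order, $X$ and $Y_P$. Hence
\[
\E\,\rho_j\big(\widehat{M^{(i)}}\big)\le C\,\E\Big[\mathbf 1[Y_{u_i}=j]\,\rho_j\big(\widehat{M^{(i)}}\big)\Big].
\]

Now condition on the unordered sets $P^+=P\cup\{u_i\}$ and $S_i$, and on $Y_{P^+}$ and $X_{S_i}$. Then $u_i$ is uniform among the $p$ elements of $P^+$. So the expectation on the right becomes
\[
\frac1p\sum_{u\in P^+:\,Y_u=j}\rho_j(\widehat{M_u}),
\]
where $M_u$ is the link from $u$ to $v$ after pinning $S_i$ and carrying out~\eqref{eq:install} on $P^+\setminus\{u\}$.

Apply Theorem~\ref{thm:probe}(2) to the network in which $S_i$ is pinned and~\eqref{eq:install} is carried out at all $u\in P^+$ with $Y_u\ne j$. All splices are at distance at least $r$ from $v$, so the remaining elements of $P^+$ are still at distance at least $r$. Splicing $Q_j$ at all of them gives a feasible network, because the outcome we conditioned on has positive probability. Thus the last sum is at most $Ce^{-\alpha r}$, and each expectation in~\eqref{eq:steps} is at most $Ce^{-\alpha r}/p$. Averaging~\eqref{eq:cost} over the order proves the lemma.
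\end{proof}

\begin{theorem}\label{thm:ci}
Every stable class with SSM is coupling independent.
\end{theorem}

\begin{proof}
Let $R$ be large, $L=\lceil\sqrt R\rceil$ and $h=d^{2L}$, so that $h^L\ge d^{2R}$ and $R>Lr_0$. Apply Lemma~\ref{lem:recursion} $L$ times with $k/p=h$, and then apply~\eqref{eq:single}. This gives
\[
\Gamma(d^{2R},R)\le C^{L+1}h\,e^{-\alpha(R-Lr_0)}K_n=e^{-\alpha R+O(\sqrt R)}K_n.
\]
Fix $R$, independently of $n$, so that the right side is at most $bK_n/2$.

Consider any $N,v,a,g$ in the definition of $K_n$. Obtain $g'$ from $g$ by substituting a fixed value for every variable at distance less than $2R$ from $v$. Then $|g-g'|\le d^{4R}$. Let $S$ be the sphere of radius $R$ around $v$. It is at distance at least $R$ from $v$ and from the arguments of $g'$, and $f$ and $g'$ are independent given $X_S$. Hence $|\Cov(f,g')|\le\Gamma(d^{2R},R)$, and
\[
|\E[g\mid X_v=a]-\E g|\le2d^{4R}+\frac{|\Cov(f,g')|}{\mu_v(a)}\le2d^{4R}+\frac{K_n}2.
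\]
Since $K_n$ is finite, it follows that $K_n\le4d^{4R}$.
\end{proof}

\section{Counting Algorithms}

\subsection{Decay of total influence}

Let $\phi(r)$ be the supremum of $W_1(\mu^{v=a},\mu)$ over a class, when only disagreements at distance at least $r$ from $v$ are counted. The next lemma follows~\cite{CFGZZ24}. We include its proof because we allow arbitrary hard constraints.

\begin{lemma}\label{lem:decay}
For a coupling independent class of networks closed under pinning, $\phi(r)$ decays exponentially in $r$, and
\[
\sum_{u:\,\dist(v,u)\ge r}I(v,u)\le2\phi(r).
\]
\end{lemma}

\begin{proof}
Let $K\ge1$ be the constant of coupling independence, $L=\lceil4K\rceil$ and $r>L$. In an optimal coupling of $\mu^{v=a}$ and $\mu$, some sphere around $v$ of radius between $1$ and $L$ has at most $K/L$ expected disagreements. Given this sphere, the variables beyond it are independent of $X_v$.

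Two feasible assignments to the sphere that differ in $j$ places are each obtained from their common part by $j$ pinnings. The laws they induce at distance at least $r$ from $v$ are therefore within $2j\phi(r-L)$ in $W_1$. Hence $\phi(r)\le(2K/L)\phi(r-L)\le\phi(r-L)/2$.

The displayed bound follows from $I(v,u)=2\sum_a\mu_v(a)\|\mu_u^{v=a}-\mu_u\|_{\TV}$.
\end{proof}

\subsection{FPTAS from correlation decay}

\begin{lemma}\label{lem:marginal}
Let $\cN$ be a stable class with SSM. The marginals of a feasible $N\in\cN$ can be approximated deterministically with relative error $\epsilon$ in time $\mathrm{poly}(|N|,1/\epsilon)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:ci} and Lemma~\ref{lem:decay}, we can fix $R$ and $k=d^{2R}$ such that
\[
\delta:=\frac b{4(1+\ln k)}\ge4\phi(R).
\]
Let $S$ be the sphere of radius $R$ around a variable $v$. After any feasible pinning of a part of $S$, the unpinned variables of $S$ satisfy
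\begin{equation}\label{eq:total}
\sum_uI(v,u)\le\delta.
\end{equation}
Put $\eta_0=b/(4k^2)$. We define procedures of levels $\ell=0,1,\dots$. The procedure of level $\ell$ returns a distribution $\hat\mu_v$ with $|\hat\mu_v(a)-\mu_v(a)|\le2^{-\ell}\eta_0\,\mu_v(a)$ for all $a$. All questions of feasibility are answered by Corollary~\ref{cor:search}.

At level $0$, pin a sphere of large constant radius $R_0$ around $v$ according to a feasible configuration, and compute the marginal exactly. SSM and Lemma~\ref{lem:lower} give the required accuracy.

At level $\ell+1$, consider every ordering of $S$. For each feasible $x\in[q]^S$, expand $\mu_S(x)$ by the chain rule in this order and estimate each factor at level $\ell$. The products form a distribution $\hat\mu_S$. Return the average, over the orderings, of $\sum_x\hat\mu_S(x)\mu_v^x$. Here $\mu_v^x$ is computed exactly inside the sphere.

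To bound the error, put $\eta=2^{-\ell}\eta_0$. For a fixed ordering we have $\hat\mu_S=\mu_S\prod_i(1+\epsilon_i)$ with $|\epsilon_i|\le\eta$. The error $\epsilon_i$ depends only on the first $i$ coordinates. It has mean zero given the first $i-1$, because the estimates are distributions. Let $f_i$ be the probability of $X_v=a$ given the first $i$ coordinates. Since $|\prod_i(1+\epsilon_i)-1-\sum_i\epsilon_i|\le k^2\eta^2$, the additive error at $a$ is at most
\[
\sum_i\big|\E[(f_i-f_{i-1})\epsilon_i]\big|+k^2\eta^2\le\eta\sum_i\E|f_i-f_{i-1}|+k^2\eta^2.
\]
By~\eqref{eq:total}, the average of $\E|f_i-f_{i-1}|$ over the orderings is at most $\delta/(|S|-i+1)$. So the error is at most $\eta\delta(1+\ln k)+k^2\eta^2\le b\eta/2$. Values of probability zero receive the estimate zero. The relative error is therefore at most $\eta/2$.

Each level makes $O(1)$ calls to the previous one. In exact arithmetic over the fixed number field of the weights, each level multiplies bit lengths by $O(1)$. Taking $\ell=O(\log(1/\epsilon))$ proves the lemma.
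\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Coupling independence is Theorem~\ref{thm:ci}. For the FPTAS, use Corollary~\ref{cor:search} to find a feasible $\sigma$, and return $0$ if there is none. As in~\cite{JVV86}, the partition function is the weight of $\sigma$ divided by $\prod_{i=1}^n\Pr[X_i=\sigma_i\mid X_j=\sigma_j\text{ for }j<i]$, where $n$ is the number of variables. Estimate each factor with relative error $\epsilon/(4n)$ by Lemma~\ref{lem:marginal}.
\end{proof}

\subsection{Implications for graph families}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:standard} and Theorem~\ref{thm:stable}, it only remains to derive SSM from coupling independence. Apply Lemma~\ref{lem:decay} to the class of pinned instances, and fix $r_1\ge1$ with $\phi(r_1)\le1/2$. If $\mu_v(a)>0$, then with probability at least $1/2$ the configuration on the sphere of radius $r_1$ is compatible with $X_v=a$. Hence all nonzero marginals are at least a constant $b'>0$.

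Let $\sigma,\tau$ be feasible and differ only at distance at least $r\ge1$ from $v$. Let $S$ be the sphere of radius $r$, and let $\nu$ be the measure conditioned on the common part of $\sigma,\tau$ at distance less than $r$. Both $\mu_v^\sigma$ and $\mu_v^\tau$ are mixtures of marginals $\nu_v^x$ with $x\in[q]^S$ feasible for $\nu$.

Pin $S$ to $x$ one variable at a time. When $j$ variables remain, one of them has $I(v,u)\le2\phi(r)/j$, and pinning it moves the marginal at $v$ by at most $\phi(r)/(jb')$. Thus $\|\nu_v^x-\nu_v\|_{\TV}\le\phi(r)(1+2r\ln d)/b'$, which is exponentially small in $r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tree}]
By Proposition~\ref{prop:standard}, forests form a stable class with SSM. Take $r_0,b,R,\delta,R_0$ for this class. On forests,~\eqref{eq:total} holds with $\delta/2$ in place of $\delta$.

Now consider the stable class defined by $\cG_{\Delta,g}$. Its balls of radius $R'=\lfloor g/2\rfloor-1$ are trees. By conditioning on a sphere, the SSM inequality holds in this class with the distance replaced by its minimum with $R'$. Lemmas~\ref{lem:glue} and~\ref{lem:lower}, Corollary~\ref{cor:search} and the procedure of level $0$ use SSM only at fixed distances. They therefore remain valid, with the same constants, when $g$ is large.

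To verify~\eqref{eq:total}, additionally pin the sphere of radius $R'$ around $v$ to a feasible assignment. This leaves $v$ and $S$ in a forest, and changes their joint law by at most $d^{2R}C_0e^{-\alpha(R'-R)}$ in total variation. So~\eqref{eq:total} holds for large $g$. The algorithm and its analysis use nothing else.
\end{proof}

\section{Correlation Decay without Approximability}

In this section we prove Theorem~\ref{thm:hard}. The critical Ising model on the square grid has polynomial decay of correlations. Adding edges that carry no interaction makes distances logarithmic, which turns this into exponential decay. Nevertheless, the total magnetizations of weakly coupled grids can encode a cut. As in Sly's reduction~\cite{Sly10}, we reduce from \textsc{Max-Cut}, with one gadget for each vertex.

Let $\tau=\sqrt2-1$. The edge weight $1+\tau\sigma_x\sigma_y$, for spins $\pm1$, defines the critical Ising model on $\mathbb Z^2$. Besides monotonicity and the Griffiths inequalities, we use two known results.
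\begin{itemize}
\item[(I1)] In a ferromagnetic Ising model with arbitrary fields and pinned spins, switching a boundary set from all $-1$ to all $+1$ changes $\E\sigma_v$ by no more than it does without the fields and pins~\cite[Theorem~1.1]{DSS23}.
\item[(I2)] At criticality, the center of a box of radius $r$ with $+1$ boundary has $\E\sigma_0=O(r^{-1/8})$. In an $L\times L$ grid with free boundary, $\E\sigma_x\sigma_y=\Omega(L^{-1/4})$ whenever $x,y$ are at distance at least $L/10$ from each other and from the boundary~\cite{CHI15}.
\end{itemize}

\subsection{The construction}

We use \emph{active} edges of weight $1-\tau\sigma_x\sigma_y$ and \emph{inert} edges of weight $1$. Let $L\ge2$ be a power of two. Let $\ell$ be the least even integer with $\theta:=\tau^\ell\le L^{-1/2}$. An instance has three parts.
\begin{enumerate}
\item There are $n\le L$ \emph{blocks}, each an $L\times L$ grid of active edges. After the odd sites are flipped, a block is a critical ferromagnet.
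\item There is a collection of \emph{wires}. These are active paths of length $\ell$ or $\ell+1$ whose ends are pairwise distinct even sites of blocks. Summing out the interior of a wire gives the weight $1+\theta\sigma_x\sigma_y$ or $1-\tau\theta\sigma_x\sigma_y$, respectively, up to a power of two.
\item There is an inert scaffold. Each dyadic square of side at least $2$ in a block gets a new vertex, joined to its four subsquares and to the squares of the same size that share a side with it. The top vertices of the blocks are joined by a balanced binary tree.
\end{enumerate}
The maximum degree is at most $9$ and the diameter is $O(\log L)$. Two sites of a block at grid distance $r$ are at distance $O(\log(2+r))$.

To obtain a Holant instance, replace each vertex by \textsc{Equality} of arity $9$. Subdivide each active edge by the binary function $1-\tau\sigma_x\sigma_y$, and each inert edge by the ternary constant function $1$. Attach the unary constant function $1$ to every unused argument. These four functions form $\cF$, and the resulting graphs form $\cG$. The arities are distinct, so the graph determines the instance.

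A partial configuration is feasible exactly when it is consistent at each \textsc{Equality}, so search is tractable. Each Holant variable is either a copy of a spin or an independent uniform bit, and distances change by at most a constant factor and an additive constant. It therefore suffices to prove SSM for the spins.

\begin{lemma}
These instances have SSM.
\end{lemma}

\begin{proof}
Let two pinnings differ at distance $D$ from $v$. Then $D=O(\log L)$, and we may assume that $D$ is large. Put $h=\lfloor c_1D\rfloor$ and $r=\lfloor e^{c_2D}\rfloor$. Choose the constant $c_1$ so that $2h<\ell$ and $h\le D/4$. Then choose $c_2$ so that $r^2\tau^h=e^{-\Omega(D)}$ and every grid box of radius $r$ lies within distance $D/4$ of its center.

Suppose that $v$ is in a block. Consider the sites of this block in the box of radius $r$ around $v$, together with the first $h$ interior vertices of each wire leaving them. The pinnings agree on this region, so it suffices to compare two arbitrary assignments outside it.

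Summing out a wire segment gives a field at its end in the box. This field changes by $O(\tau^h)$ between the two assignments. Making all these fields equal changes the marginal at $v$ by $O(r^2\tau^h)$. With equal fields, monotonicity and (I1) bound the effect of the grid boundary by its effect without fields and pins. By the Griffiths inequalities and (I2), this is $O(r^{-1/8})$. Both errors are $e^{-\Omega(D)}$.

Suppose that $v$ is on a wire. If both ends are more than $h$ steps away, the influence on $v$ is $O(\tau^h)$. Otherwise exactly one end $x$ is within $h$ steps. Up to an error $O(\tau^h)$, the conditional law of $v$ then depends only on $\sigma_x$. The previous case applies to $x$, which is at distance at least $3D/4$ from the disagreements. Finally, scaffold spins are independent of all others.
\end{proof}

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
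Let $H$ be a graph on $n$ vertices, and define
\[
\mathrm{val}(H)=\max_{z\in\{\pm1\}^n}\Big(-\sum_{ij\in E(H)}z_iz_j\Big)=2\,\mathrm{maxcut}(H)-|E(H)|.
\]
Let $L$ be the least power of two that is at least $n^{40}$. Put $s=\lceil L^{0.8}\rceil$ and $\Lambda=sn$. Choose $t$ uniformly from $\{\Lambda,2\Lambda,\dots,J\Lambda\}$, where $J=\lfloor L^{0.1}/n\rfloor$.

Take one block for each vertex of $H$. Add $t$ wires of length $\ell$ within each block, and $s$ wires of length $\ell+1$ between the two blocks of each edge. Choose all ends independently and uniformly among the even sites of the appropriate blocks. The number of wires is $w=O(n^2L^{0.9})$, so $w^2/L^2=o(1)$ and $w\theta^2=o(1)$. In particular, the ends are distinct with probability $1-o(1)$.

\emph{Averaging over the wires.}
Up to a known power of two, the partition function is $Z_0^nY$. Here $Z_0$ is the partition function of one block, and $Y$ is the expected product of the wire weights under independent blocks. We define $Y$ in this way even if ends coincide.

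Let $x_i$ be $\sqrt\theta$ times the average spin on the even sites of block $i$. For fixed spins, the mean weight of a wire is $1+x_i^2$ or $1-\tau x_ix_j$. Hence $\E Y=e^{F(H)+O(w\theta^2)}$, where
\[
F(H)=\ln\E\exp\Big(t\sum_ix_i^2-\tau s\sum_{ij\in E(H)}x_ix_j\Big).
\]
For two fixed spin configurations, the two weights of a random wire have covariance $O(\theta^2)$. So $\E Y^2\le e^{O(w\theta^2)}(\E Y)^2$. By Chebyshev's inequality, $\ln Y=F(H)+o(1)$ with probability $1-o(1)$.

\emph{Concentration within a block.}
Let $\psi(y)=\ln\E e^{yx_1^2}$ and $a=\psi'(t)$. The function $\psi'$ is nondecreasing and at most $\theta$. By (I2) and the Griffiths inequalities, $\psi'(0)=\Omega(\theta L^{-1/4})$. In particular, $sa=\Omega(L^{0.05})=\Omega(n^2)$.

Put $\epsilon=1/(10n^2)$. The total increase of $\ln\psi'$ on $[0,\infty)$ is $O(\log L)$. Thus all but $O(n^2\log L)=o(J)$ choices of $t$ satisfy $\psi'(t+\Lambda)\le(1+\epsilon)\psi'(t-\Lambda)$. Fix such a $t$, and let $\nu$ be the law of $x_1$ tilted by $e^{tx_1^2}$. Then $\E_\nu e^{\pm\Lambda(x^2-a)}\le e^{\epsilon\Lambda a}$, and so
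\begin{equation}\label{eq:conc}
\E_\nu e^{\Lambda|x^2-a|}\le2e^{\epsilon\Lambda a}.
\end{equation}

\emph{Reading off the cut.}
We have $F(H)-n\psi(t)=\ln\E_{\nu^n}\exp(-\tau s\sum_{ij}x_ix_j)$. Write $x_i=z_i|x_i|$. By symmetry we may take the signs $z_i$ to be uniform and independent of each other and of the absolute values. Since $|x_ix_j|$ lies between $x_i^2$ and $x_j^2$,
\[
\Big|\tau s\sum_{ij\in E(H)}(x_ix_j-az_iz_j)\Big|\le\Lambda\sum_i|x_i^2-a|.
\]
For an upper bound on $F(H)$, apply~\eqref{eq:conc} directly. For a lower bound, keep one optimal sign vector and apply Jensen's inequality and~\eqref{eq:conc}. We obtain
\[
|F(H)-n\psi(t)-\tau sa\cdot\mathrm{val}(H)|\le2n+sa/10.
\]

Let $H'$ be another graph on $n$ vertices, and use the same $t$ for it. If $\mathrm{val}(H)>\mathrm{val}(H')$, then $F(H)-F(H')\ge(\tau-1/5)sa-4n$, which tends to infinity. The factor $Z_0^n$ is common to both instances. So an FPRAS decides, with high probability, which of two distinct values $\mathrm{val}(H),\mathrm{val}(H')$ is larger.

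To decide whether $\mathrm{maxcut}(H)\ge k$ for $|E(H)|/2<k\le|E(H)|$, let $H'$ be a matching with $2k-|E(H)|-1$ edges, and pad both graphs with isolated vertices to the same size. The two values have different parities, and $\mathrm{val}(H)>\mathrm{val}(H')$ exactly when $\mathrm{maxcut}(H)\ge k$. An FPRAS therefore gives $\mathrm{NP}\subseteq\mathrm{BPP}$, and hence $\mathrm{NP}=\mathrm{RP}$.
\end{proof}

\end{document}
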